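\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{df}{Definition}[section]
\allowdisplaybreaks

\title{On the growth of domains after a quench in the two-dimensional random-bond Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Glauber dynamics of the Ising ferromagnet on $\Z^2$ with i.i.d.\ couplings, quenched from infinite temperature into the ordered phase. Huse and Henley predicted that the domains grow like a power of $\ln t$, whereas later simulations suggested a law $t^{1/z}$ with a disorder-dependent exponent. We rule out the second scenario, however weak the disorder: outside a set of times of density zero on the scale $\ln\ln t$, the radius of the domain at the origin is $t^{o(1)}$. We give a corresponding bound for the equal-time correlation function. The proof shows that a macroscopic domain wall does not move on any polynomial time scale. It needs no regularity of the surface tension.
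\\[.3cm]{\bf Keywords:} coarsening, random-bond Ising model, Glauber dynamics, pinning, surface tension\\
{\bf AMS 2020 Mathematics Subject Classification:} 60K35, 60K37, 82C44
\end{abstract}

\section{Introduction and results}
\subsection{Preliminary facts}

Let $J=(J_e)$ be i.i.d.\ positive random variables indexed by the edges of $\Z^2$, and fix $\beta>0$. Each site carries a Poisson clock of rate one, with independent uniform marks in $[0,1]$. When the clock at $v$ rings, the spin at $v$ becomes $+1$ if the mark is at most
\[
\Big(1+\exp\Big\{-2\beta\Big(h+\sum_{u\sim v}J_{uv}\sigma(u)\Big)\Big\}\Big)^{-1},
\]
and $-1$ otherwise. The external field $h$ is zero unless we say otherwise. All processes below use the same couplings, clocks and marks, so the order between configurations is preserved. We write $\IP,\IE$ for the law of the \emph{environment} $J$, and $\PP,\EE$ for the joint law of the environment and the dynamics. Two conditions are in force throughout.

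\medskip\noindent
{\bf Condition D.} The variable $J_e$ is not almost surely constant.

\medskip\noindent
{\bf Condition B.} We have $J_-\le J_e\le J_+$ for some constants $J_-,J_+$ with $\beta J_->\beta_c:=\frac12\ln(1+\sqrt2)$.

\medskip
For a given law with compact support in $(0,\infty)$, Condition B holds at all low temperatures. For a given $\beta>\beta_c$, it holds for all laws supported close enough to $1$.

Let $\Lambda_r=[-r,r]^2\cap\Z^2$, and let $\mu_r$ be the Gibbs measure in $\Lambda_r$ with plus boundary condition. Put $m_0(J)=\lim_r\mu_r(\sigma(0))$ and $m=\IE m_0$. By Griffiths' inequalities, $m>0$. We denote by $\sigma_t^+$ and $\sigma^-_t$ the processes started from the two constant configurations. The \emph{quench} $\sigma_t$ is the process started from i.i.d.\ fair spins, independent of everything else.

After a quench, domains of the two phases form and grow. For constant couplings their walls are expected to move by curvature, which gives domains of size $t^{1/2}$. Huse and Henley~\cite{HH} argued in 1985 that random couplings pin the walls, and that the size becomes $(\ln t)^4$. This has been debated ever since. Paul, Puri and Rieger~\cite{PPR} found an algebraic law $t^{1/z}$ in simulations, with $z$ depending on the temperature and on the disorder, and explained it by barriers that grow logarithmically with the size. Later simulations~\cite{CLMPZ,PP} indicate a crossover to slower growth. We refer to~\cite{Cor} for a survey.

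The rigorous results concern other situations. For constant couplings at low temperature, a droplet of size $L$ disappears in quasi-polynomial time by~\cite{LMST}, and in polynomial time by the recent work of Ganguly and Gheissari~\cite{GG}. Gheissari and Sly~\cite{GS} study rapid ordering into a single phase. For random couplings the closest work is that of Wouts. He constructed the surface tension and studied its large deviations in~\cite{W1}, and proved a lower bound on the autocorrelation in the coexistence region in~\cite{W2}. Nucleation in a small field is treated in~\cite{BGW}. We know of no earlier theorem which excludes an algebraic growth law for the quench.

\medskip
At positive temperature, domain walls have to be distinguished from thermal fluctuations. We do this by comparing three copies driven by the same noise, as proposed by Derrida~\cite{Der} and by Hinrichsen and Antoni~\cite{HA}. Note that $\sigma^-_t\le\sigma_t\le\sigma_t^+$.

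\begin{df}
The domain radius $\cR(t)$ is the supremum of the integers $r\ge0$ such that either $\sigma_t=\sigma_t^+$ on $\Lambda_r$, or $\sigma_t=\sigma^-_t$ on $\Lambda_r$.
\end{df}

\subsection{Results}

The \emph{density} of a set of times $\cT$ will mean the limit, as $u\to\infty$, of the proportion of $[0,u]$ occupied by $\{\ln\ln t:t\in\cT\}$.

\begin{theo}\label{t1}
There is a deterministic set of times $\cT$ of density one such that, for every $a>0$,
\[
\lim_{t\to\infty,\ t\in\cT}\PP[\cR(t)\ge t^a]=0 .
\]
\end{theo}

In particular, $\cR(t)$ does not grow like $t^{1/z}$ for any finite $z$. The next result concerns the correlation function.

\begin{theo}\label{t2}
For all $a,\eps>0$ and all large enough $t\in\cT$,
\[
\frac1{|\Lambda_{t^a}|^2}\sum_{u,v\in\Lambda_{t^a}}\EE[\sigma_t(u)\sigma_t(v)]\le m^2-t^{-\eps}.
\]
\end{theo}

With domains of size $t^{1/z}$ and $a<1/z$, the left-hand side would approach $m^2$ at a polynomial rate. Both theorems rest on a statement which holds at all times. Let $\sigma_t^{L,h}$ be the process with field $h$ which starts from $-1$ on $\Lambda_L$, and whose spins outside $\Lambda_L$ are frozen at $+1$.

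\begin{theo}\label{t3}
For every $q>0$,
\[
\limsup_{L\to\infty}\ \sup_{0\le h\le L^{-3}}\ \sup_{t\le L^q}\EE[\sigma_t^{L,h}(0)]\le -m .
\]
\end{theo}

We have $\sigma^{L,h}_t\ge\sigma_t^-$ and $\EE\sigma_t^-(0)\to-m$ (see Lemma~\ref{plus}). Hence the two processes agree at the origin with high probability when $t\to\infty$ and $t\le L^q$. By monotonicity, if an initial configuration is $-1$ on the dilation $LU$ of an open set $U$, then the minus phase still occupies each macroscopic point of $LU$ at time $L^q$. So there is no motion by curvature on any polynomial time scale. Also, a small field $h$ cannot push a wall over a distance $h^{-1/3}$ in a time polynomial in $1/h$.

Let us describe the proof of Theorem~\ref{t3}. One could look for a rare closed ring of weak couplings. But the barrier of such a ring is comparable to the logarithm of its probability, and this gives only a fixed power of $L$. We use instead a bounded number of \emph{pins}. A pin is a segment, of length of order $\ln L$, along which a wall is slightly cheaper than usual. We show that a pin which saves $A\ln L$ can have probability at least of order $L^{-1/2}$, however large $A$ is. Pins can therefore be found near all the vertices of a regular polygon of size $L$. If the polygon has many sides, the wall pulls weakly on each pin, and it cannot leave one without paying a fixed fraction of $A\ln L$.

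In Section~\ref{s2} we define good environments and show that they are typical. Section~\ref{s3} contains the proof of Theorem~\ref{t3}, and Section~\ref{s4} those of Theorems~\ref{t1} and~\ref{t2}. The letters $c,C$ denote positive constants which may change from line to line. No constant depends on the realization of the environment.

\section{Definition of $L$-good environments}\label{s2}

\subsection{The dual metric}

Let $\LL=(\Z+\frac12)^2$ be the dual lattice, and fix $o\in\LL$. To the edge dual to $e$ we give the coupling $K_e$ defined by $\tanh K_e=e^{-2\beta J_e}$. By Condition B, $K_-\le K_e\le K_+$ with $0<K_-<K_+<\beta_c$. From now on we identify the environment with $K$.

For a subgraph $H$ of $\LL$, let $G_H(a,b)$ be the two-point function of the Ising model on $H$ with couplings $K$ and free boundary condition. It equals $\phi_H(a\leftrightarrow b)$, where $\phi_H$ is the free random-cluster measure with cluster weight $2$ and edge parameters $1-e^{-2K_e}$; see~\cite{Gr}. We omit $H$ when $H=\LL$, and we put
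\[
d(a,b)=-\ln G(a,b).
\]
This is the free energy of a wall from $a$ to $b$. By the FKG inequality, $G_H$ increases with $H$ and with $K$, and $d$ satisfies the triangle inequality. Comparison with the constant couplings $K_+$ and $K_-$ gives $0<c_0\le1\le C_0$ such that
\begin{equation}\label{lip}
c_0|a-b|\le d(a,b)\le C_0|a-b| .
\end{equation}
We set $\kappa=C_0/c_0$. The following inequality, of Simon--Lieb type, is standard.

\begin{lm}\label{SL}
Let $H$ be obtained from $H'$ by deleting edges whose endpoints lie in a set $U$. Then
\[
G_{H'}(a,b)\le G_H(a,b)+\sum_{s\in U}G_H(a,s)G_{H'}(s,b).
\]
\end{lm}

\begin{proof}
We may assume that the graphs are finite. Take a sourceless random current on $H$ and a current on $H'$ with sources $a,b$. In their sum, $a$ is connected within $H$ to some $s\in U\cup\{b\}$. By the switching lemma \cite[Lemma 2.2]{ADS}, the normalized weight of this event is $G_H(a,s)G_{H'}(s,b)$. The total normalized weight is $G_{H'}(a,b)$.
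\end{proof}

By the subadditive ergodic theorem and \eqref{lip}, there is a deterministic norm $\tau$, the surface tension, such that $d(o,o+z)=\tau(z)+o(|z|)$ almost surely. For large $M$, the base points $a$ such that $|d(a,a+z)-\tau(z)|\le\eps|z|+M$ for all $z$ have density close to one. By the ergodic theorem, every point of a ball of large radius $r$ is then within $\eps r$ of such a base point. Hence
\begin{equation}\label{shape}
\lim_{r\to\infty}\frac1r\max_{|a|,|b|\le r}|d(a,b)-\tau(b-a)|=0\qquad\IP\text{-a.s.}
\end{equation}
We do not know whether $\tau$ is differentiable or strictly convex.

\subsection{The cost of a cheap segment}

The next lemma is the only place where Condition D is used. It concerns the slope of the lower deviation rate of the surface tension, which is discussed in~\cite{W1}. The proof combines coarse graining with a change of measure, as Lacoin~\cite{Lac} does for directed polymers.

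\begin{lm}\label{fast}
For every $\eta\in(0,1]$ there is $\delta>0$ with the following property. For every large enough $v\in\Z^2$, there is $g\in[\delta|v|,C_0|v|]$ such that
\[
\IP[d(o,o+v)\le\tau(v)-g]\ge e^{-\eta g}.
\]
\end{lm}

\begin{proof}
Write $N=|v|$, $G=G(o,o+v)$ and $\lambda=\eta/2$. The measure $\phi$ is dominated by a homogeneous subcritical one, for which the cluster size has an exponential tail~\cite{Hut}. Since $G\ge e^{-C_0N}$, there is a constant $A_0$ such that, for large $N$,
\begin{equation}\label{short}
G\le2\phi(\text{an open path of at most $A_0N$ steps joins $o$ to $o+v$}).
\end{equation}

\emph{Step 1: covering the paths.} Let $M\ge2$ be an integer and let $N$ be large. We construct families $\mathcal F_w$ of edge sets, for $w\in\{M^k:0\le k<M^3\}$, such that every path from $o$ with at most $A_0N$ steps lies in a member of some $\mathcal F_w$, and
\begin{equation}\label{cover}
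|F|\le CwN\quad(F\in\mathcal F_w),\qquad \ln|\mathcal F_w|\le C\,\frac{\ln M}M\,\frac Nw .
\end{equation}
Here $C$ does not depend on $M$.

Let the path $\pi$ rest at its endpoint until time $T$, the first multiple of $M^{M^3}$ above $A_0N$. Cut $[0,T]$ into blocks of length $M^k$, and let $V_k(i)$ be the mean velocity of $\pi$ on the block containing step $i$. By orthogonality, $\sum_{k<M^3}\sum_i|V_k(i)-V_{k+1}(i)|^2\le T$. So some $k<M^3$ satisfies
\[
\sum_i|V_k(i)-V_{k+1}(i)|^2\le T/M^3 .
\]
Put $w=M^k$. Call a block of length $Mw$ \emph{straight} if it contributes at most $w/M$ to this sum. At most $T/(M^2w)$ blocks are not straight. In a straight block, the Cauchy--Schwarz inequality shows that each point $\pi(jw)$ is within $w$ of the linear interpolation between the two ends.

Tile the plane by squares of side $w$. Record the square occupied at the end of each block of length $Mw$, and which blocks are straight. In the other blocks, record also the squares of all the points $\pi(jw)$. There are at most $(CM^2)^{T/(Mw)}$ records, and a record determines the whole path up to an error $Cw$. For each record, let $F$ consist of the edges within $Cw$ of the reconstructed points $\pi(jw)$. This gives \eqref{cover}.

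\emph{Step 2: the influence of the couplings.} Let $\mathcal A$ be the event that an open path in $F$ joins $o$ to $o+v$, and let $f=f_F=\phi(\mathcal A)\le G$. We discard the sets $F$ which contain no such path. We claim that
\begin{equation}\label{infl}
\sum_{e\in F}\partial_{K_e}\ln f\ge cN .
\end{equation}
We use the Hamming distance argument of~\cite{GP}. Let $X$ be the least number of closed edges on a path in $F$ from $o$ to $o+v$, and let $\omega_e$ indicate that $e$ is open. The function $X+\sum_{e\in F}\omega_e$ is increasing, and $X=0$ on $\mathcal A$. By the FKG inequality,
\[
\sum_{e\in F}\partial_{K_e}f\ge\sum_{e\in F}\mathrm{Cov}_\phi(\omega_e,1_{\mathcal A})\ge\phi(X)f .
\]
Fix $\zeta>0$ with $K_++\zeta<\beta_c$. Adding $\zeta$ to all couplings amounts to adding a parallel copy of each edge. In the new measure the old edges dominate $\phi$, and each new edge is open with conditional probability at least $\tanh\zeta$. The new model is still subcritical, so
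\[
e^{-cN}\ge\phi\big((\tanh\zeta)^X\big)\ge(\tanh\zeta)^{\phi(X)} .
\]
Thus $\phi(X)\ge cN$, which proves \eqref{infl}.

\emph{Step 3: change of measure.} For $s\in[0,1]$, let $\IP_s$ have density $\prod_{e\in F}(1+s(K_e-\IE K_e))$ with respect to $\IP$. As a function of $e^{2K_e}-1$, the quantity $f$ is a ratio of two affine functions with nonnegative coefficients. Hence $f$ and $\partial_{K_e}f\ge0$ vary by bounded factors when $K_e$ ranges over $[K_-,K_+]$, and so does $\partial_{K_e}f^\lambda$. Let $\mathrm{Cov}_e$ be the covariance with respect to $K_e$ alone, under its original law. We have $\mathrm{Cov}_e(K_e,f^\lambda)\ge\mathrm{Var}(K_e)\min_{K_e}\partial_{K_e}f^\lambda$. Condition D and \eqref{infl} give
\[
\frac{d}{ds}\IE_sf^\lambda=\sum_{e\in F}\IE_s\,\mathrm{Cov}_e(K_e,f^\lambda)\ge c\lambda N\,\IE_sf^\lambda .
\]
By integration and the Cauchy--Schwarz inequality,
\[
\IE f^\lambda\le e^{-c\lambda sN}\IE_sf^\lambda\le e^{-c\lambda sN+s^2|F|}(\IE G^{\eta})^{1/2}.
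\]
For $F\in\mathcal F_w$, take $s$ to be a small multiple of $\lambda/w$. The exponential factor is then at most $e^{-c\lambda^2N/w}$. Choose $M=M(\lambda)$ so large that this dominates the entropy in \eqref{cover}. By \eqref{short} we have $G^\lambda\le2\sum_Ff_F^\lambda$. Hence, for some $\gamma=\gamma(\eta)>0$,
\[
\IE G^\lambda\le2M^3e^{-\gamma N}(\IE G^\eta)^{1/2}.
\]
On the other hand, $\IE G^\lambda\ge e^{-\lambda\tau(v)-o(N)}$ by Jensen's inequality and \eqref{shape}. So for large $N$,
\[
\IE\exp\{\eta(\tau(v)-d(o,o+v))\}\ge e^{\gamma N}.
\]
Put $\delta=\gamma/(2\eta)$. If the conclusion failed for all $g\in[\delta N,C_0N]$, this expectation would be at most $e^{\gamma N/2}+\eta C_0N$. This is a contradiction.
\end{proof}

\subsection{Pins}

Fix $q>0$ until the end of Section~\ref{s3}, and put
\begin{equation}\label{const}
\ell=\ln L,\qquad\rho=\frac{2(q+6)}{c_0}\,\ell,\qquad\Delta=8C_0\rho,\qquad A=\frac{40\kappa\Delta}{\ell},\qquad\eta=\frac1{4A}.
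\end{equation}
The numbers $A$ and $\eta$ do not depend on $L$. Let $\delta$ be given by Lemma~\ref{fast}.

Let $a_1,\dots,a_n$ be the vertices, in counterclockwise order, of a regular polygon inscribed in the circle of radius $\frac12$ around the origin. Let $\be_i$ be the unit vector along $a_{i+1}-a_i$. We rotate the polygon so that $\tau$ is differentiable at every $\be_i$, and we put $p_i=\nabla\tau(\be_i)$. Then $p_i\cdot z\le\tau(z)$ for all $z$, with equality at $\be_i$. Consider the compact sets
\[
I_i=\{z:\tau(z-a_i)+\tau(a_{i+1}-z)=\tau(a_{i+1}-a_i)\}.
\]
For large $n$,
\begin{equation}\label{sep}
I_i\subset B(a_i,1/20),\qquad I_i\cap I_j=\emptyset\ \text{ unless } j\in\{i-1,i,i+1\}\bmod n .
\end{equation}
Indeed, $I_i$ has diameter $O(1/n)$, so it can meet $I_j$ only if the cyclic distance $k$ between $i$ and $j$ is bounded. A common point gives
\[
\tau(a_j-a_i)+\tau(a_{j+1}-a_{i+1})\le\tau(a_{i+1}-a_i)+\tau(a_{j+1}-a_j).
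\]
The ratio of the two sides is $k+O(1/n)$, so $k\le1$.

We fix $n$ large, then $N$ large, and let $v_i\in\Z^2$ be a nearest point to $N\be_i$. For $p\in\{p_{i-1},p_i\}$ we then have
\[
\tau(v_i)-p\cdot v_i\le2C_0(2\pi N/n+1)\le\delta|v_i|/4 .
\]
Let $2g_i$ be the number which Lemma~\ref{fast} assigns to $v_i$. By Lemma~\ref{SL} and \eqref{lip}, there is a constant $W$ such that $G_{B(z,W)}(z,z+v_i)\ge\frac12G(z,z+v_i)$ in every environment. Hence the event
\[
\mathcal A_i(z)=\{-\ln G_{B(z,W)}(z,z+v_i)\le\tau(v_i)-2g_i+1\}
\]
has probability at least $e^{-2\eta g_i}$. It is increasing in $K$, and it depends only on the couplings in $B(z,W)$. On this event,
\begin{equation}\label{block}
d(z,z+v_i)\le p\cdot v_i-g_i\qquad\text{for }p\in\{p_{i-1},p_i\}.
\end{equation}
Let $k_i=\lceil A\ell/g_i\rceil$. We say that there is a \emph{pin of type $i$ at $x$} if $\mathcal A_i(x+jv_i)$ occurs for $0\le j<k_i$. By Harris' inequality, this has probability at least $cL^{-2\eta A}=cL^{-1/2}$. From now on, constants may depend on $q$ and on the choices just made.

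Given $x_1,\dots,x_n\in\LL$, the points $x_i+jv_i$, $0\le j\le k_i$, are the \emph{marked points of pin $i$}. The last of them is $y_i=x_i+k_iv_i$. Let $\cZ$ be the set of all marked points, and $\cZ_i$ the set of those of pins $i$ and $i+1$. We let $i$ run over $\Z$, repeating the pins periodically, and we order the marked points first by $i$ and then by $j$. On this ordered set we define a function $g$, up to an additive constant, by
\[
g(x_i+jv_i)=g(x_i)+jg_i,\qquad g(x_{i+1})=g(y_i).
\]
It records the free energy saved along the pins.

\begin{df}\label{good}
An environment $K$ is $(L,\eps)$-good if there are points $x_i$ with $|x_i-La_i|\le\eps L$, and an environment $K^\circ$ with metric $d^\circ$, such that:
\begin{itemize}
\item[(i)] $K_-\le K^\circ\le K$, and $K^\circ=K$ outside the balls $B(z,W)$, $z\in\cZ$;
\item[(ii)] $|d(a,b)-\tau(b-a)|\le\eps\max(L,|a|,|b|)$ for all $a,b\in\LL$;
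\item[(iii)] for all $i$ and all $s\le z\le t$ in $\cZ_i$,
\[
d^\circ(s,t)\ge d(s,z)+d(z,t)+g(t)-g(s)-\eps\ell .
\]
\end{itemize}
\end{df}

One should think of $K^\circ$ as the environment with the pins erased.

\begin{lm}\label{lgood}
There is a sequence $\eps_L\to0$ such that $K$ is $(L,\eps_L)$-good with probability tending to one. We call such environments $L$-good.
\end{lm}

\begin{proof}
It suffices to treat a fixed $\eps$. Item (ii) holds with high probability by \eqref{shape}. Choose scales $b'_L$ and $b_L$ such that
\[
\sqrt L+\max_{|z|\le2L}|\IE d(o,o+z)-\tau(z)|\ \ll\ b_L'\ \ll\ b_L\ \ll\ L .
\]

We plant the pins, a device familiar from random constraint satisfaction~\cite{AC}. Let $K^\circ$ have law $\IP$. Independently, let the $x_i$ be independent, with $x_i$ uniform in the square $Q_i$ of side $b_L$ centered at $La_i$. Given these points, let $K$ have law $\IP$ conditioned on a pin of type $i$ at $x_i$ for every $i$. The conditioning is increasing and local, so we can couple $K$ and $K^\circ$ in such a way that (i) holds. The density of $K$ with respect to $\IP$ is
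\[
\prod_{i=1}^n\frac1{|Q_i|}\sum_{x\in Q_i}\frac{1\{\text{pin of type $i$ at }x\}}{\IP[\text{pin of type $i$ at }x]} .
\]
The factors are independent, with mean one and variance at most $C\ell^2L^{1/2}/b_L^2\to0$. So the law of $K$ is within $o(1)$ of $\IP$ in total variation. It remains to prove (iii) in the planted model. Error terms below are understood in probability.

Write $p=p_i$, $x=y_i$ and $y=x_{i+1}$. If $s\le t$ belong to the same pin, then \eqref{shape}, centered at that pin, gives
\begin{equation}\label{same}
d^\circ(s,t)\ge p\cdot(t-s)-o(\ell).
\end{equation}
We claim that, uniformly over $s$ in pin $i$ and $t$ in pin $i+1$,
\begin{equation}\label{lin}
d^\circ(s,t)\ge p\cdot(x-s)+d^\circ(x,y)+p\cdot(t-y)-o(\ell).
\end{equation}
Item (iii) follows from \eqref{same} and \eqref{lin} by summing \eqref{block} along the pins, and using $d^\circ\ge d$ and the triangle inequality.

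To prove \eqref{lin} we average increments, as is done for Busemann functions in~\cite{Hof}. Fix $M$, and let $u\in\Z^2$ be a nearest point to $M\ell\be_i$. Let $\psi(j)$ be the expectation of $d^\circ(x-ju,y+ju)$, and let $j_0=\lfloor b'_L/|u|\rfloor$. For $j\le j_0$, the law of $(x-ju,y+ju)$ is within $o(1)$ of that of $(x,y)$. By \eqref{lip}, it follows that
\[
\psi(j+1)-\psi(j)=\psi(1)-\psi(0)+o(\ell),
\]
uniformly in $j$. Both $y-x$ and $u$ have direction $\be_i+o(1)$. So every subgradient $p'$ of $\tau$ at $y-x$ satisfies $p'\cdot u=\tau(u)-o(\ell)$. Convexity and the choice of $b'_L$ give $\psi(j_0)-\psi(0)\ge j_0(2\tau(u)-o(\ell))$. Therefore $\psi(1)-\psi(0)\ge2\tau(u)-o(\ell)$, and the nonnegative variable
\[
d^\circ(x-u,x)+d^\circ(x,y)+d^\circ(y,y+u)-d^\circ(x-u,y+u)
\]
has mean $o(\ell)$. Using \eqref{shape} around $x$ and $y$, we obtain
\begin{align*}
d^\circ(s,t)&\ge d^\circ(x-u,y+u)-d^\circ(x-u,s)-d^\circ(t,y+u)\\
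&\ge d^\circ(x,y)+[\tau(u)-\tau(u+s-x)]+[\tau(u)-\tau(u+y-t)]-o(\ell).
\end{align*}
The vectors $s-x$ and $y-t$ are $O(\ell)$, uniformly in $M$, and $\tau$ is differentiable at $\be_i$. So for large $M$ the brackets differ from $p\cdot(x-s)$ and $p\cdot(t-y)$ by an arbitrarily small multiple of $\ell$. This proves \eqref{lin}.
\end{proof}

\section{Proof of Theorem~\ref{t3}}\label{s3}

\subsection{Some auxiliary results}

Split each vertex of $\LL$ into two halves joined by a new edge. One half carries the north and east edges, and the other carries the south and west edges. We still locate both halves at the original vertex. The old edges have weights $\tanh K_e$, and the new ones have weight $1$. All degrees are now three, so an even subgraph is a family of vertex-disjoint simple cycles. We call these cycles \emph{contours}.

For a finite subgraph $H$ of the split lattice, let $\nu_H$ be the law on even subgraphs which is proportional to the product of the weights, and let $Z(H)$ be its normalization. The walls of a configuration with law $\mu_L$ have law $\nu_{H_L}$, where $H_L$ is the split dual box. The spin at the origin is $(-1)^{\#}$, where $\#$ is the number of contours surrounding the origin. Flipping the spin at $v$ adds the boundary of the face of $v$, modulo $2$.

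We define $G_H$ and $\phi_H$ on subgraphs of the split lattice by giving infinite couplings to the new edges. Then $G_H\le G$. We need two known facts. First, deleting edges of $H$ makes some couplings of the original model infinite. So by Griffiths' inequalities,
\begin{equation}\label{grif}
\nu_H[(-1)^\#]\ge\mu_r(\sigma(0))\ge m_0\qquad\text{if }H\subset H_r .
\end{equation}
Second, a uniform even subgraph of a sample of $\phi_H$ has law $\nu_H$~\cite{GJ}. The parity of $\#$ is linear modulo $2$, so
\begin{equation}\label{odd}
\nu_H(\#\text{ is odd})=\tfrac12\,\phi_H(\text{an open cycle surrounds the origin}).
\end{equation}
We also use the following random-line bound; compare~\cite{PV}.

\begin{lm}\label{loop}
Let $w_1,\dots,w_k\in\LL$ and $w_{k+1}=w_1$. Under any $\nu_H$, the expected number of contours which visit these points in this cyclic order is at most
\[
C^k\exp\Big\{-\sum_{j=1}^kd(w_j,w_{j+1})\Big\}.
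\]
\end{lm}

\begin{proof}
Fix the halves which are visited, and delete consecutive repetitions. If one vertex remains, the bound is trivial. Otherwise the contour $\gamma$ consists of connecting edges and vertex-disjoint paths $\pi_j$, where $\pi_j$ goes from $w_j$ to a neighbor $w'_j$ of $w_{j+1}$. Write $\mathrm{wt}$ for the product of the weights, and let $H^j$ be $H$ without the vertices of $\pi_1,\dots,\pi_{j-1}$. The probability of $\gamma$ is
\[
\mathrm{wt}(\gamma)\frac{Z(H\setminus\gamma)}{Z(H)}\le\prod_j\mathrm{wt}(\pi_j)\frac{Z(H^j\setminus\pi_j)}{Z(H^j)} .
\]
Fix the $w_j'$ and sum over the paths, starting with the last one. By the high-temperature expansion, the sum over $\pi_j$ is at most $G_{H^j}(w_j,w_j')\le Ce^{-d(w_j,w_{j+1})}$.
\end{proof}

Taking $k=2$ and using \eqref{lip}, we get for all $w$ and $r$
\begin{equation}\label{long}
\nu_H(\text{a contour of diameter at least $r$ visits }w)\le Ce^{-c_0r/2}.
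\end{equation}

\subsection{Geometry of a good environment}

Fix an $L$-good environment. We write $X\gtrsim X'$ for $X\ge X'-o(\ell)$, and $X\approx X'$ for $X=X'+o(\ell)$. The errors are uniform over good environments and over the points involved. Define
\[
E_i(w)=d(x_i,w)+d(w,y_{i+1})-d(x_i,y_{i+1}),\qquad Y_i=\{w:E_i(w)\le\Delta\},\qquad Y=\bigcup_iY_i .
\]
The function $E_i$ is nonnegative and $2C_0$-Lipschitz. The set $Y$ is the corridor in which the wall will be trapped.

By Definition~\ref{good}(ii) and \eqref{lip}, a point with $E_i(w)=O(\ell)$ is within $o(L)$ of $LI_i$. Since $a_j\in I_{j-1}\cap I_j$, \eqref{sep} gives the following.
\begin{itemize}
\item[(S)] A point with $E_i(w)=O(\ell)$ lies in $B(La_i,L/10)$. It is at distance at least $cL$ from all pins other than $i$ and $i+1$, and from all $Y_j$ with $j\notin\{i-1,i,i+1\}\bmod n$.
\end{itemize}

\begin{lm}\label{dec}
For all $a,b\in\LL$ and $\cZ'\subset\cZ$, there are $s\in\cZ'\cup\{a\}$ and $t\in(\cZ\setminus\cZ')\cup\{b\}$ such that
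\[
d(a,b)\gtrsim d(a,s)+d^\circ(s,t)+d(t,b).
\]
\end{lm}

\begin{proof}
Let $H'$ be $\LL$ without the edges of the balls $B(z,W)$, $z\in\cZ'$. Define $H$ in the same way from $\cZ$. Apply Lemma~\ref{SL} to $H'\subset\LL$, starting from $b$. Then apply it to $H\subset H'$, starting from the point just obtained. This bounds $G(a,b)$ by a sum of $O(\ell^2)$ terms $G(a,s)G_H(s,t)G(t,b)$, in which $s$ and $t$ are at bounded distance from the sets in the statement. Finally, $G_H\le e^{-d^\circ}$ by Definition~\ref{good}(i).
\end{proof}

We deduce that $d$ is almost additive on $\cZ_i$. Let $z_1\le z_2<z_3$ in $\cZ_i$, and apply the lemma to $z_1,z_3$ with $\cZ'=\{z\in\cZ_i:z\le z_2\}$. Both $s$ and $t$ are marked. Since $d^\circ\ge d$, we have $E_i(t)=O(\ell)$, so $t\in\cZ_i$ by (S). Thus $s\le z_2<t$, and Definition~\ref{good}(iii) gives
\[
d(z_1,z_3)\approx d(z_1,z_2)+d(z_2,z_3).
\]
Define a coordinate $\theta$ by $\theta(z)=\theta(x_i)+d(x_i,z)$, for $z$ in pin $i$ and for $z=x_{i+1}$. Over one turn it increases by
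\[
\Theta=\sum_{i=1}^nd(x_i,x_{i+1}).
\]
For $s\le t$ in $\cZ_i$ we now have
\begin{equation}\label{theta}
d(s,t)\approx\theta(t)-\theta(s),\qquad d^\circ(s,t)\gtrsim\theta(t)-\theta(s)+g(t)-g(s),\qquad g(t)-g(s)\le\kappa\,d(s,t).
\end{equation}
The last inequality follows from $g_i\le C_0|v_i|$ and \eqref{lip}.

We say that a pair $(s,t)\in\cZ_i^2$ is an \emph{anchor} of $w$ if
\begin{equation}\label{anchor}
d^\circ(s,w)+d^\circ(w,t)\le\theta(t)-\theta(s)+2\Delta .
\end{equation}
In that case $E_i(w)=O(\ell)$. Anchors locate a point along the corridor.

\begin{lm}\label{lanchor}
\begin{itemize}
\item[(a)] Every $w\in Y_i$ has an anchor in $\cZ_i^2$ which is also an anchor of the neighbors of $w$.
\item[(b)] Every anchor satisfies $|g(t)-g(s)|\le3\kappa\Delta$.
\item[(c)] If $(s,t)\in\cZ_i^2$ and $(s',t')\in\cZ_j^2$ are anchors of the same point and $|i-j|\le1$, then $|g(s')-g(s)|\le7\kappa\Delta$.
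\end{itemize}
\end{lm}

\begin{proof}
(a) Lemma~\ref{dec} with $\cZ'=\cZ$ gives marked points $s,t$ such that
\[
d(x_i,w)\gtrsim d(x_i,s)+d^\circ(s,w),\qquad d(w,y_{i+1})\gtrsim d^\circ(w,t)+d(t,y_{i+1}).
\]
They belong to $\cZ_i$ by (S). Adding the two inequalities gives \eqref{anchor} with $\Delta+o(\ell)$ in place of $2\Delta$.

(b) If $s\le t$, then \eqref{theta} and \eqref{anchor} give $g(t)-g(s)\lesssim2\Delta$. If $s>t$, they give $d(s,t)\lesssim-d(s,t)+2\Delta$, whence $g(s)-g(t)\lesssim\kappa\Delta$.

(c) Call the point $w$, and suppose that $g(s')>g(s)+7\kappa\Delta$. By (b), both $s$ and $t$ precede both $s'$ and $t'$, and $g(s')-g(t)>4\kappa\Delta$.

Each of the pairs $(s,s')$, $(t,t')$ and $(t,s')$ lies in a single $\cZ_k$. This is clear if $i=j$. Otherwise three consecutive pins are involved, and by (S) the point $w$ is far from the first and the third. By \eqref{anchor}, the second point of an anchor is never in an earlier pin than its first point. If both are in the same pin, then $w$ is within $O(\ell)$ of that pin. So $t$ is not in the first pin, and $s'$ is not in the third. As $t<s'$, both are in the middle pin, which proves the assertion.

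We may therefore use \eqref{theta} for these pairs:
\begin{align*}
\theta(s')-\theta(s)+\theta(t')-\theta(t)&\lesssim d(s,w)+d(w,s')+d(t,w)+d(w,t')\\
&\le\theta(t)-\theta(s)+\theta(t')-\theta(s')+4\Delta .
\end{align*}
Hence $\theta(s')-\theta(t)\lesssim2\Delta$, and so $g(s')-g(t)\lesssim2\kappa\Delta$. This is a contradiction.
\end{proof}

The \emph{gate} $\Gamma_i$ is the set of points which have an anchor $(s,t)$ with
\[
|g(s)-g(x_i)-20\kappa\Delta|\le7\kappa\Delta .
\]
Recall that $g(y_i)-g(x_i)\ge A\ell=40\kappa\Delta$. By Lemma~\ref{lanchor}(b), both points of such an anchor belong to pin $i$, and their values of $g$ are at least $10\kappa\Delta$ away from $g(x_i)$ and from $g(y_i)$. In particular $|\Gamma_i|=O(\ell^2)$. The next lemma says that a wall between two consecutive gates follows both pins to their ends.

\begin{lm}\label{funnel}
If $a\in\Gamma_i$ and $b\in\Gamma_{i+1}$, then $d(a,b)\gtrsim d(a,y_i)+d(y_i,x_{i+1})+d(x_{i+1},b)$.
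\end{lm}

\begin{proof}
Let $(s,t)$ and $(s',t')$ be the anchors of $a$ and $b$ given by the definition of the gates. Put $X=d^\circ(s,a)+d(a,b)+d^\circ(b,t')$. Going from $a$ to $b$ through $t$ and $s'$, we get
\[
X\lesssim\theta(t')-\theta(s)+4\Delta .
\]
Lemma~\ref{dec}, with $\cZ'$ the marked points of pin $i$, gives $d(a,b)\gtrsim d(a,u)+d^\circ(u,u')+d(u',b)$. Here $u$ is in pin $i$ or equals $a$. By (S), $u'$ is in pin $i+1$ or equals $b$. Put $z=u$ if $u$ is in pin $i$, and $z=s$ otherwise. Put $z'=u'$ if $u'$ is in pin $i+1$, and $z'=t'$ otherwise. The triangle inequalities for $d$ and $d^\circ$ give
\[
X\gtrsim d(s,z)+d^\circ(z,z')+d(z',t')\gtrsim\theta(t')-\theta(s)+g(z')-g(z).
\]
Thus $g(z')-g(z)\lesssim4\Delta$. This excludes both $z=s$ and $z'=t'$, since either would give $g(z')-g(z)\ge10\kappa\Delta$. So $u$ is in pin $i$ and $u'$ is in pin $i+1$. By \eqref{theta}, $d^\circ(u,u')\gtrsim d(u,y_i)+d(y_i,x_{i+1})+d(x_{i+1},u')$, and the lemma follows.
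\end{proof}

\subsection{Upper bound for the weight of rings}

Write $\mu=\mu_L$. A \emph{ring} is a contour which is contained in $Y$ and surrounds the origin.

Every ring visits $\Gamma_1,\dots,\Gamma_n$ in this cyclic order. To see this, run along it counterclockwise, repeatedly, following the polar angle continuously. To each point $w$ attach an integer $i$ such that $w\in Y_i$ and the angle of $w$ is within $\frac14$ of the lifted angle of $a_i$. Attach also an anchor $(s,t)\in\cZ_i^2$ as in Lemma~\ref{lanchor}(a). Make these choices periodically. By (S), consecutive indices differ by at most one. By Lemma~\ref{lanchor}(c), $g(s)$ changes by at most $7\kappa\Delta$ at each step, and it goes from $-\infty$ to $+\infty$. Its first passages above the levels $g(x_i)+20\kappa\Delta$ give the required points $w_i\in\Gamma_i$.

Let $w$ be a point of the ring between $w_j$ and $w_{j+1}$. Apply Lemma~\ref{funnel} to the $n-1$ other arcs, and use $d(x_i,w_i)+d(w_i,y_i)\ge d(x_i,y_i)$. We obtain
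\begin{align*}
&d(w_j,w)+d(w,w_{j+1})+\sum_{i\ne j}d(w_i,w_{i+1})\\
&\qquad\gtrsim d(x_j,w_j)+d(w_j,w)+d(w,w_{j+1})+d(w_{j+1},y_{j+1})+\theta(x_{j+n})-\theta(y_{j+1})\\
&\qquad\gtrsim\Theta+E_j(w).
\end{align*}
There are $O(\ell^{2n})=L^{o(1)}$ choices for the points $w_i$. By Lemma~\ref{loop}, the expected number of rings is at most $L^{o(1)}e^{-\Theta}$. The expected number of rings through $w$ is at most $L^{o(1)}e^{-\Theta-\min_jE_j(w)}$.

Call a ring \emph{exposed} if it has a point with $\min_jE_j\ge\Delta/2$, or if the configuration contains another contour of diameter at least $\rho$. Given a ring $\gamma$, the other contours have law $\nu_{H_L\setminus\gamma}$. Hence, by \eqref{long} and \eqref{const},
\begin{equation}\label{upper}
\mu(\text{number of exposed rings})\le L^{2+o(1)}e^{-\Theta}\big(e^{-\Delta/2}+e^{-c_0\rho/2}\big)\le L^{-q-4+o(1)}e^{-\Theta}.
\end{equation}

\subsection{Lower bound for the weight of rings}

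Let $S$ be the event that the number of rings is odd. Put
\[
D_i=\{w:d(x_i,w)+d(w,x_{i+1})\le d(x_i,x_{i+1})+3\ell\}.
\]
By \eqref{theta}, $E_i\lesssim3\ell$ on $D_i$. So all points within distance $\rho$ of $D_i$ belong to $Y_i$. Apply Lemma~\ref{SL} to the graph induced by $D_i$. Only the points $s\in D_i$ with a neighbor outside $D_i$ contribute to the sum. There are $O(L^2)$ of them, and each contributes at most $CL^{-3}G(x_i,x_{i+1})$. Therefore, for large $L$,
\[
G_{D_i}(x_i,x_{i+1})\ge\tfrac12e^{-d(x_i,x_{i+1})}.
\]

Condition on the contours which are not contained in $Y$. By \eqref{long}, with probability at least $\frac12$ they all have diameter less than $\rho$, and then they avoid every $D_i$. The remaining contours have law $\nu_H$, where $H$ is the split graph on $Y$ without the vertices of the conditioned contours. If $x_i$ is joined to $x_{i+1}$ inside $D_i$ for every $i$, then by (S) these paths form a closed walk which winds once around the origin. So \eqref{odd} and the FKG inequality give
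\begin{equation}\label{lower}
\mu(S)\ge2^{-n-2}e^{-\Theta}.
\end{equation}

\subsection{Conclusion}

Suppose that two configurations differ only at $v$, and that exactly one of them is in $S$. We claim that one of them has an exposed ring. Let $\mathcal C$ and $\mathcal C'$ be their families of contours meeting the face of $v$. All other contours are the same, so one of these families, say $\mathcal C$, contains a ring $\gamma$. In particular $v\ne0$.

If the face and all contours of $\mathcal C$ were contained in $Y$, so would be all contours of $\mathcal C'$. The numbers of rings in $\mathcal C$ and $\mathcal C'$ would then have the same parity, because the spin at the origin is unchanged. Hence the face, or another contour of $\mathcal C$, leaves $Y$. Either there is another contour of diameter at least $\rho$, or $\gamma$ comes within $\rho+2$ of the complement of $Y$. In the second case $\gamma$ has a point with $\min_jE_j\ge\Delta-2C_0(\rho+2)\ge\Delta/2$. This proves the claim.

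Let $\Phi$ be the equilibrium rate of jumps from $S$ to its complement, divided by $\mu(S)$. The flip rates are reversible and at most one. So the claim, \eqref{upper} and \eqref{lower} give $\Phi\le L^{-q-2+o(1)}$. Let $\mu_S=\mu(\cdot\mid S)$. The generator applied to $\mu_S$ is a signed measure of total variation norm $\Phi$, and the semigroup $P_t$ contracts this norm. Therefore
\begin{equation}\label{tv}
\|\mu_SP_t-\mu_S\|_{\rm TV}\le t\Phi=o(1)\qquad\text{for }t\le L^q .
\end{equation}

Let $\mathsf N$ be the number of rings. If $\mathsf N\ge2$, then all rings are exposed. Hence $\mu(|\mathsf N-1_S|)=o(\mu(S))$. Given any ring, the mean spin at the origin is at most $-m_0$, by \eqref{grif}. It follows that
\[
\mu(\sigma(0)1_S)=\mu(\sigma(0)\mathsf N)+o(\mu(S))\le(-m_0+o(1))\mu(S).
\]
The all-minus configuration lies below a sample of $\mu_S$. By \eqref{tv}, the mean of $\sigma^{L,0}_t(0)$ in an $L$-good environment is therefore at most $-m_0+o(1)$, for all $t\le L^q$.

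A field $h\le L^{-3}$ multiplies the Gibbs probability of each configuration by $1+o(1)$, uniformly. So the same argument applies to $\sigma_t^{L,h}$. Averaging over the environment and using Lemma~\ref{lgood}, we obtain Theorem~\ref{t3}. \qed

\section{Proofs of Theorems~\ref{t1} and~\ref{t2}}\label{s4}

Let $M_R(t)$ and $M_R^\pm(t)$ be the averages of $\sigma_t$ and $\sigma_t^\pm$ over $\Lambda_R$.

\subsection{Relaxation within a phase}

\begin{lm}\label{plus}
For $R\ge1$ and integers $1\le j\le c\ln t$,
\[
\EE|M_R^\pm(t)\mp m|\le C(e^{-cj}+j/R).
\]
In particular, $\EE\sigma_t^\pm(0)\to\pm m$ as $t\to\infty$.
\end{lm}

\begin{proof}
In a large box, condition on the contours which are not contained in $H_j$. By \eqref{long}, the probability that one of them surrounds the origin is at most $Ce^{-cj}$. With \eqref{grif}, this gives $m_0\ge\mu_j(\sigma(0))-Ce^{-cj}$.

Let $\xi_v$ be the spin at $v$ at time $t$ for the dynamics in $v+\Lambda_j$, with plus initial and boundary conditions. Then $\sigma_t^+(v)\le\xi_v$. The spectral gap of this dynamics is at least $e^{-Cj}$, by the standard bound for bounded interactions in the plane~\cite{Mar}. For $j\le c\ln t$ we thus get
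\[
m\le\EE\sigma_t^+(v)\le\EE\xi_v\le m+Ce^{-cj}.
\]
Under $\PP$, the field $(\xi_v)$ has range of dependence $O(j)$. So its average over $\Lambda_R$ has standard deviation at most $Cj/R$. This proves the bound for $\sigma^+$, and the bound for $\sigma^-$ follows by symmetry.
\end{proof}

\subsection{Large domains stop the coarsening}

\begin{lm}\label{stop}
Let $a\in(0,1)$ and $q>1$, and let $s$ be large enough. If $\PP[\cR(s)\ge s^a]>a$, then $\PP[\cR(t)\ge s^3]\le a$ for all $t\in[s,s^q]$.
\end{lm}

\begin{proof}
Let $r=\lfloor s^a\rfloor$, and let $U_v^\pm$ be the event that $\sigma_s=\sigma_s^\pm$ on $v+\Lambda_r$. By spin-flip symmetry, each of these events has probability at least $a/2$. Fix $n_0$ with $(1-a/2)^{n_0}\le a/8$. Choose a set $V$ of $n_0$ sites of $\Lambda_{s^3/2}$ at mutual distances at least $s^2$.

Information travels at finite speed. So up to an event of probability $o(1)$, the events $U^\pm_v$ are determined by the initial spins, couplings, clocks and marks within distance $s^2/3$ of $v$. Hence, with probability at least $1-a/4-o(1)$, there are $v,v'\in V$ for which $U_v^-$ and $U_{v'}^+$ occur.

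By Lemma~\ref{plus}, we can fix $k$ such that the following holds for all large $t$. With probability at least $1-a/4$, each of the $n_0$ boxes $v+\Lambda_k$, $v\in V$, contains a site where $\sigma_t^+\ne\sigma_t^-$.

For a site $u$ in one of these boxes, let $\hat\sigma^u$ be the process which starts at time $0$ from $-1$ on $u+\Lambda_{r-k}$, with the other spins frozen at $+1$. We have $\hat\sigma^u\ge\sigma^-$ at all times. So if $u\in v+\Lambda_k$ and $U_v^-$ occurs, then $\sigma_s\le\hat\sigma_s^u$ everywhere. On this event,
\[
\sigma_t^-(u)\le\sigma_t(u)\le\hat\sigma_t^u(u)\qquad\text{for all }t\ge s .
\]
By Theorem~\ref{t3} with exponent $2q/a$, and by Lemma~\ref{plus}, the two outer terms are equal with probability $1-o(1)$, uniformly in $t\in[s,s^q]$. The same argument applies with the signs exchanged, and only a bounded number of sites $u$ is involved.

Altogether, with probability at least $1-a/2-o(1)$, the configuration $\sigma_t$ differs from $\sigma_t^+$ somewhere in $v+\Lambda_k$, and from $\sigma_t^-$ somewhere in $v'+\Lambda_k$. Then $\cR(t)<s^3$.
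\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t1}]
For $a\in(0,1)$, let $\mathcal B_a=\{s>e:\PP[\cR(s)\ge s^a]>a\}$. By Lemma~\ref{stop}, if $s\in\mathcal B_a$ is large, then $[s^{3/a},s^q]$ does not meet $\mathcal B_a$. In the variable $\ln\ln t$, the set $\mathcal B_a$ therefore has measure at most $\ln(3/a)$ in every distant interval of length $\ln q$. Since $q$ is arbitrary, $\mathcal B_a$ has density zero.

The sets $\mathcal B_{1/j}$ increase with $j$. Choose $t_j\uparrow\infty$ such that, for all $T\ge t_j$, the set $\mathcal B_{1/j}$ occupies a proportion at most $1/j$ of $[e,T]$ in the variable $\ln\ln t$. Let $\cT$ be the complement of $\bigcup_{j\ge2}\big(\mathcal B_{1/j}\cap[t_j,t_{j+1})\big)$ in $(e,\infty)$. It has density one, and it meets each $\mathcal B_a$ in a bounded set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $R=t^a$, and drop $R$ and $t$ from the notation for the averages. Suppose that $\EE M^2>m^2-t^{-\eps}$ for arbitrarily large $t\in\cT$. By Lemma~\ref{plus} with $j=\lfloor c\ln t\rfloor$, there is $b>0$ such that, at these times,
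\[
\EE[(M^+-M)(M-M^-)]\le m^2-\EE M^2+C\,\EE|M^+-m|\le Ct^{-2b}.
\]
Both factors on the left are nonnegative, so $X=\min(M^+-M,\,M-M^-)$ has mean at most $Ct^{-b}$.

In $\Lambda_R$, the configuration $\sigma_t$ differs from one of $\sigma_t^\pm$ at only $X|\Lambda_R|/2$ sites. So for $1\le r\le R/2$, it agrees with that configuration on $u+\Lambda_r$ for all but a proportion $Cr^2X$ of the sites $u\in\Lambda_{R/2}$. By translation invariance, $\PP[\cR(t)<r]\le Cr^2t^{-b}$. Taking $r$ to be a small power of $t$ contradicts Theorem~\ref{t1}.
\end{proof}

\section*{Final comments}

We have excluded algebraic growth, but we have not proved the law $(\ln t)^4$ of Huse and Henley. That law corresponds to barriers of order $L^{1/4}$, while we only show that they exceed every multiple of $\ln L$. To get a power of $L$ by this method, one would need at least a polynomial dependence of $\delta$ on $\eta$ in Lemma~\ref{fast}.

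We expect Theorems~\ref{t1} and~\ref{t2} to hold without exceptional times. Our argument leaves open the possibility that large domains appear abruptly at some rare times; Lemma~\ref{stop} shows that the coarsening would then stall for a superpolynomial time. A restriction of a similar kind appears in the bounds of Kohn and Otto~\cite{KO} for deterministic coarsening, which hold on average in time.

Finally, Condition B is used to have exponential decay in the dual model, uniformly in the environment. We have not treated diluted couplings, or the part of the ordered phase where $\beta J_-\le\beta_c$.

\begin{thebibliography}{99}
\small
\bibitem{AC} D. Achlioptas, A. Coja-Oghlan. Algorithmic barriers from phase transitions. \emph{Proc. FOCS} (2008).
\bibitem{ADS} M. Aizenman, H. Duminil-Copin, V. Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334 (2015).
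\bibitem{BGW} T. Bodineau, B. Graham, M. Wouts. Metastability in the dilute Ising model. arXiv:1109.0449.
\bibitem{Cor} F. Corberi. Coarsening in inhomogeneous systems. arXiv:1504.00104.
\bibitem{CLMPZ} F. Corberi, E. Lippiello, A. Mukherjee, S. Puri, M. Zannetti. Growth law and superuniversality in the coarsening of disordered ferromagnets. arXiv:1010.2951.
\bibitem{Der} B. Derrida. How to extract information from simulations of coarsening at finite temperature. \emph{Phys. Rev. E} 55 (1997).
\bibitem{GG} S. Ganguly, R. Gheissari. Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.
\bibitem{GS} R. Gheissari, A. Sly. Rapid phase ordering of Ising dynamics on $\Z^2$. arXiv:2605.08052.
\bibitem{Gr} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{GJ} G. Grimmett, S. Janson. Random even graphs. \emph{Electron. J. Combin.} 16 (2009).
\bibitem{GP} G. Grimmett, M. Piza. Decay of correlations in random-cluster models. \emph{Comm. Math. Phys.} 189 (1997).
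\bibitem{HA} H. Hinrichsen, M. Antoni. Identification of domain walls in coarsening systems at finite temperature. \emph{Phys. Rev. E} 57 (1998).
\bibitem{Hof} C. Hoffman. Geodesics in first passage percolation. \emph{Ann. Appl. Probab.} 18 (2008).
\bibitem{HH} D. Huse, C. Henley. Pinning and roughening of domain walls in Ising systems due to random impurities. \emph{Phys. Rev. Lett.} 54 (1985).
\bibitem{Hut} T. Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. \emph{Probab. Math. Phys.} 1 (2020).
\bibitem{KO} R. Kohn, F. Otto. Upper bounds on coarsening rates. \emph{Comm. Math. Phys.} 229 (2002).
\bibitem{Lac} H. Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Comm. Math. Phys.} 294 (2010).
\bibitem{LMST} E. Lubetzky, F. Martinelli, A. Sly, F. Toninelli. Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality. \emph{J. Eur. Math. Soc.} 15 (2013).
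\bibitem{Mar} F. Martinelli. Lectures on Glauber dynamics for discrete spin models. \emph{Lecture Notes in Math.} 1717, Springer, 1999.
\bibitem{PP} H. Park, M. Pleimling. Domain growth and aging scaling in coarsening disordered systems. arXiv:1207.3041.
\bibitem{PPR} R. Paul, S. Puri, H. Rieger. Domain growth in random magnets. \emph{Europhys. Lett.} 68 (2004).
\bibitem{PV} C.-E. Pfister, Y. Velenik. Large deviations and continuum limit in the 2D Ising model. \emph{Probab. Theory Related Fields} 109 (1997).
\bibitem{W1} M. Wouts. Surface tension in the dilute Ising model. The Wulff construction. arXiv:0804.2208.
\bibitem{W2} M. Wouts. Slow dynamics for the dilute Ising model in the phase coexistence region. arXiv:1206.2952.
\end{thebibliography}

\end{document}
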